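\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,amscd}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb K}
\newcommand{\calC}{\mathcal C}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
\newcommand{\frakS}{\mathfrak S}
\newcommand{\sfT}{\mathsf T}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\demo}{\hfill$\triangle$}

\title[Distributional forms and $h$-vectors]
{Distributional Forms on Simplicial Fans and the Monotonicity of $h$-Vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

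\begin{document}

\begin{abstract}
We prove that the $h$-vector of a Cohen--Macaulay or Buchsbaum complex cannot decrease under any simplicial subdivision.
This answers a question of Kalai and Stanley and proves a conjecture stated by Stanley in 1992,
who established the case of quasi-geometric subdivisions.
We adapt Licht's double complex of discrete distributional differential forms to simplicial fans.
It recovers a known duality that expresses the $h$-numbers through ranks of residue pairings,
and these pairings converge when the subdivision is collapsed onto the original complex.
The result extends to pairs of complexes and to homological subdivisions.
It also answers a question of Athanasiadis on short cubical $h$-vectors.
\end{abstract}

\maketitle

\section{Introduction}

The face numbers of a simplicial complex $\Delta$ are commonly encoded in its $h$-vector $h(\Delta)$,
which is nonnegative if $\Delta$ is Cohen--Macaulay \cite{StanleyBook}.
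The face numbers cannot decrease when $\Delta$ is replaced by a subdivision $\Delta'$,
but the $h$-numbers are alternating sums of them.
Kalai and Stanley asked whether nevertheless
\begin{align}
 \label{eq:monotone}
 h(\Delta') \geq h(\Delta)
\end{align}
holds componentwise for Cohen--Macaulay complexes.
This question led Stanley to the theory of local $h$-vectors \cite{Stanley92}.
He proved \eqref{eq:monotone} for \emph{quasi-geometric} subdivisions,
in which no face of $\Delta'$ has all its vertices in a face of $\Delta$ of smaller dimension \cite[Theorem 4.10]{Stanley92}.
His argument also covers Buchsbaum complexes, and hence triangulated manifolds.
He conjectured that no condition on the subdivision is needed \cite[Conjecture 4.11]{Stanley92};
see also the survey \cite{AthSurvey}.

Local $h$-vectors have since been developed in many directions \cite{AthCubical,AthFlag,JMS,KatzStapledon}.
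As far as we know, the quasi-geometric hypothesis has not been removed from \eqref{eq:monotone}.
The known approach writes $h(\Delta')-h(\Delta)$ as a sum of local terms and shows that each of them is nonnegative,
and Chan \cite{Chan} has shown that local $h$-vectors of general subdivisions can have arbitrarily negative entries.

The main result of this article, Theorem \ref{thm:main}, proves Stanley's conjecture in every dimension and over every field.
We show more: the increment $h(\Delta')-h(\Delta)$ dominates the increment of every Buchsbaum subcomplex of the same dimension.
We also settle the cubical analogue of the problem, posed by Athanasiadis \cite[Question 4.7]{AthCubical}.

\medskip

The difficulty and its remedy can be seen in a small example, built on one due to Chan (see \cite[Example 2.3]{Stanley92}).
Let $\Delta$ consist of the tetrahedra $1234$ and $1235$, and put a new vertex $w$ into their common triangle.
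We subdivide the tetrahedra as follows:
\begin{align}
 \label{eq:example}
 1235 \;\rightsquigarrow\; w125,\; w135,\; w235,
 \qquad\qquad
 1234 \;\rightsquigarrow\; 1234,\; w123.
\end{align}
The old triangle $123$ has been pushed into the interior of the tetrahedron $1234$ to make room for $w123$.
The local $h$-polynomial of that tetrahedron is $-t^2$.

In order to apply linear algebra, one assigns a vector $p_v$ of a four-dimensional space to each vertex $v$,
so that every tetrahedron becomes a basis.
Stanley's method amounts to choosing $p_w$ in the span of $p_1,p_2,p_3$.
This flattens $w123$ and is therefore not admissible.
We choose instead
\begin{align*}
 p_w = p_1 + s\,b
\end{align*}
with a generic vector $b$, and let $s$ tend to zero.
Now three tetrahedra are flattened in the limit.
The point is to measure the $h$-numbers by quantities to which flattened simplices contribute nothing.

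\medskip

We obtain such quantities from a residue pairing, whose rank we compute with an idea from finite element theory.
Licht \cite{Licht} splits the derivative of a piecewise polynomial form into a cellwise derivative and a jump operator $\sfT$,
and treats the two as the differentials of a double complex.
The rows are computed cell by cell.
The columns decompose into chain complexes of local patches, which are controlled by a topological condition.
Comparing the two computations relates forms without jumps to forms concentrated on lower-dimensional skeletons.

We apply this scheme to the cones spanned by the vectors $p_v$.
The cellwise derivative is replaced by the Koszul operator $\kappa$, and the forms retain their normal components.
If $\Delta^m$ denotes the set of faces with $m$ vertices, then a typical diagram for the above example begins with
\begin{align*}
 \begin{CD}
  \calP_0\Lambda^2(\Delta^4) @>\kappa>> \calP_1\Lambda^1(\Delta^4) @>\kappa>> \calP_2\Lambda^0(\Delta^4)
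  \\
  @V{\sfT}VV @V{\sfT}VV @V{\sfT}VV
  \\
  \calP_0\Lambda^2(\Delta^3) @>-\kappa>> \calP_1\Lambda^1(\Delta^3) @>-\kappa>> \calP_2\Lambda^0(\Delta^3)
  \\
  @V{\sfT}VV @V{\sfT}VV @V{\sfT}VV
  \\
  \vdots @. \vdots @. \vdots
 \end{CD}
\end{align*}
Licht's local patch condition is the Buchsbaum property.
The rows are no longer exact, and what remains of them is a complex whose Euler characteristic is, up to sign, an $h$-number.
It follows that each $h$-number, up to a topological correction,
is the rank of a pairing between monomials and piecewise polynomials without jumps.
This pairing is a sum of one rational function per facet.
By the patch decomposition, piecewise polynomials without jumps can be carried from $\Delta$ to $\Delta'$.
The summand of every flattened facet then vanishes at $s=0$,
and \eqref{eq:monotone} follows from the semicontinuity of the rank.

The objects in this diagram are known under other names in the theory of face rings and in rigidity theory;
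see Remarks \ref{rem:known} and \ref{rem:duality}.
The pairing uses the integration map of Brion \cite{Brion}.
Moving vertices into each other is a familiar device in Whiteley's vertex splitting \cite{Whiteley}
and in work on the Lefschetz property \cite{BabsonNevo}.
The new step is the transfer of the pairing along an arbitrary subdivision.

\medskip

The article is structured as follows.
Section \ref{sect:prelim} collects facts on simplicial complexes and subdivisions.
Section \ref{sect:forms} defines the distributional forms and the integration map.
Section \ref{sect:homology} computes the homology of the double complex and derives the rank formula.
Section \ref{sect:transfer} studies the limit $s\to0$ and proves the main result.

\section{Preliminaries}
\label{sect:prelim}

This section fixes notation and recalls the topology that we need.
All complexes are finite, and homology has coefficients in a fixed field $\kk$.
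General background is found in \cite{StanleyBook} and \cite{Weibel}.

\subsection{Simplicial complexes}

Let $\Delta$ be an abstract simplicial complex whose faces have at most $d$ vertices, where $d \geq 1$.
We grade faces by their \emph{number of vertices}:
$\Delta^m$ is the set of faces $F$ with $|F|=m$, so that $\Delta^0=\{\emptyset\}$.
Every face carries a fixed orientation.
The augmented chain complex $\calC(\Delta)$ has the basis $\Delta^m$ in degree $m$, and the differential
\begin{align*}
 \partial F = \sum_{G \subset F,\; |G| = |F|-1} o(G,F)\, G,
\end{align*}
where $o(G,F)=\pm1$ are the usual incidence numbers and $o(\emptyset,\{v\})=1$.

Let $U$ be a subcomplex of $\Delta$.
We allow $U$ to be \emph{void}, that is, to have no faces at all, and then we drop it from the notation.
For $E\in\Delta$, the \emph{patch complex} $\calC(\Delta,U;E)$ is the quotient of $\calC(\Delta)$
whose basis consists of the faces that contain $E$ and do not lie in $U$.
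Its homology is written $\calH_m(\Delta,U;E)$.
For $E=\emptyset$ we recover the relative chain complex $\calC(\Delta,U)$,
and we put
\begin{align*}
 b_m(\Delta,U) := \dim \calH_m(\Delta,U).
\end{align*}
Thus $b_m(\Delta)$ is the reduced Betti number in dimension $m-1$.
For $E \neq \emptyset$ and a point $x$ in the relative interior of $E$ we have
\begin{align}
 \label{eq:local_homology}
 \calH_m(\Delta;E) \simeq \widetilde H_{m-|E|-1}(\lk E) \simeq H_{m-1}(|\Delta|,|\Delta|\setminus x).
\end{align}

\begin{definition}
 The pair $(\Delta,U)$ satisfies the \emph{local patch condition}
 if $\calH_m(\Delta,U;E)=0$ for all $m<d$ and all nonempty $E\in\Delta$.
\end{definition}

The name is taken from \cite{Licht}.
For void $U$, the condition says that $\Delta$ is a \emph{Buchsbaum} complex of dimension $d-1$.
If in addition $b_m(\Delta)=0$ for $m<d$, then $\Delta$ is \emph{Cohen--Macaulay}.
Under the local patch condition, a nonempty maximal face $C\notin U$ has $d$ vertices,
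because $\calH_{|C|}(\Delta,U;C)\neq0$.

\subsection{Face numbers}

For $0\leq i\leq d$ we define
\begin{align}
 \label{eq:h}
 h_i(\Delta,U) &:= \sum_{m=0}^{i} (-1)^{i-m}\binom{d-m}{d-i}\,|\Delta^m\setminus U|.
\end{align}
For void $U$ this is the usual $h$-vector.
For $1\leq i\leq d-1$ we also use the corrected numbers (see \cite{NovikSwartz})
\begin{align}
 \label{eq:hpp}
 h''_i(\Delta,U) &:= h_i(\Delta,U) - \binom di \sum_{m=0}^{i} (-1)^{i-m}\, b_m(\Delta,U).
\end{align}
The two extreme entries are simple.
The number $h_0$ is $1$ if $U$ is void and $0$ otherwise, and
\begin{align}
 \label{eq:hd}
 h_d(\Delta,U) = \sum_{m=0}^d (-1)^{d-m}\, b_m(\Delta,U).
\end{align}

\subsection{Subdivisions}

Let $\Delta'$ be a simplicial complex,
and let $\sigma:\Delta'\to\Delta$ be an inclusion-preserving map of faces with $\sigma(\emptyset)=\emptyset$.
We call $\sigma(G)$ the \emph{carrier} of $G$.
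For a face $F$ and a subcomplex $L$ of $\Delta$ we have the subcomplexes
\begin{align*}
 \Delta'_F := \{ G\in\Delta' \mid \sigma(G)\subseteq F\},
 \qquad
 L' := \sigma^{-1}(L).
\end{align*}
Following \cite{Stanley92}, we call $\Delta'$ a \emph{subdivision} of $\Delta$ if $\Delta'_\emptyset=\{\emptyset\}$
and if, for every nonempty $F\in\Delta$, the complex $\Delta'_F$ is a topological ball of dimension $|F|-1$
whose interior faces are those with carrier $F$.
We need only a homological consequence of this definition, which is close to the notion used in \cite{AthFlag}.

\begin{definition}
 \label{def:homological}
 We call $\Delta'$ a \emph{homological subdivision} of $\Delta$
 if, for all $G\in\Delta'$ and all $F\in\Delta$ with $F\supseteq\sigma(G)$,
 \begin{align*}
  \calH_m(\Delta'_F;G) \simeq
  \begin{cases}
   \kk & \text{if } F=\sigma(G) \text{ and } m=|F|,\\
   0 & \text{otherwise.}
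  \end{cases}
 \end{align*}
\end{definition}

Every subdivision is a homological subdivision.
For $G\neq\emptyset$ this follows from \eqref{eq:local_homology} and the local homology of a ball,
and for $G=\emptyset$ from the contractibility of a ball.
The case $F=\sigma(G)$ of the definition shows that $|G|\leq|\sigma(G)|\leq d$.

\begin{example}
 In the subdivision \eqref{eq:example}, which will accompany us throughout,
 the faces $w$, $w1$ and $w12$ have carrier $123$,
 whereas $123$ and $w123$ have carrier $1234$.
 We have $d=4$, $h(\Delta)=(1,1,0,0,0)$ and $h(\Delta')=(1,2,1,1,0)$.
 \demo
\end{example}

The next lemma is an instance of the method of acyclic carriers.

\begin{lemma}
 \label{lem:sd}
 Let $\Delta'$ be a homological subdivision of $\Delta$, let $G\in\Delta'$, and let $E=\sigma(G)$.
 There is a chain map $\sd_G:\calC(\Delta;E)\to\calC(\Delta';G)$
 with $\sd_G F\in\calC(\Delta'_F;G)$ for all faces $F\supseteq E$
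 that induces isomorphisms
 \begin{align*}
  \calH_m(\Delta,U;E)\simeq\calH_m(\Delta',U';G)
 \end{align*}
 for every subcomplex $U$.
 For $G=\emptyset$ we may take $\sd_\emptyset\emptyset=\emptyset$.
\end{lemma}

\begin{proof}
 Let $\sd_G E$ be a cycle that generates $\calH_{|E|}(\Delta'_E;G)$.
 Suppose that $F\supsetneq E$ and that $\sd_G$ has been defined in all degrees below $|F|$.
 Then $\sd_G\partial F$ is a cycle of the exact complex $\calC(\Delta'_F;G)$.
 We let $\sd_G F$ be a chain of that complex with this boundary.

 We claim that the restriction $\calC(L;E)\to\calC(L';G)$ is an isomorphism on homology for every subcomplex $L$.
 Both complexes depend only on the faces of $L$ that contain $E$, and we use induction on the number of these faces.
 If there is none, then both complexes are zero.
 If exactly one of them, say $F$, is maximal,
 then both complexes are exact for $F\neq E$, and for $F=E$ the claim holds by the choice of $\sd_G E$.
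 Otherwise let $F$ be one of the maximal ones, let $L_1$ be the complex of all subsets of $F$, and let $L_2=L\setminus\{F\}$.
 The induction hypothesis applies to $L_1$, $L_2$ and $L_1\cap L_2$.
 Since $\sigma^{-1}$ preserves unions and intersections,
 the Mayer--Vietoris sequence and the five lemma give the claim for $L$.

 The lemma follows from the cases $L=\Delta$ and $L=U$ and the five lemma.
\end{proof}

\begin{corollary}
 \label{cor:invariance}
 If $\Delta'$ is a homological subdivision of $\Delta$, then $b_m(\Delta',U')=b_m(\Delta,U)$ for all $m$.
 If $(\Delta,U)$ satisfies the local patch condition, then so does $(\Delta',U')$.
 \qed
\end{corollary}

\section{Distributional forms on simplicial fans}
\label{sect:forms}

In this section we attach polynomial forms to the faces of $\Delta$ and define the operators between them.
No topological hypothesis is needed yet.
Extending $\kk$ changes none of the Betti numbers above, so we may assume that $\kk$ is infinite.

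Let $V=\kk^d$.
A \emph{realization} of $\Delta$ assigns a vector $p_v\in V$ to every vertex $v$,
such that the vectors of each face are linearly independent.
We fix a realization and let $V_F$ be the span of the vectors $p_v$ with $v\in F$.
One may think of a simplicial fan, although the cones are allowed to overlap.
The expansion $y=\sum_{v\in F}x_vp_v$ defines coordinates $x_v$ on $V_F$.
Let $\calP_r(F)$ be the space of homogeneous polynomials of degree $r$ in these coordinates, and let
\begin{align*}
 \calP_r\Lambda^q(F) := \calP_r(F)\otimes\Lambda^qV^\ast,
 \qquad
 \calP_r\Lambda^q(\Delta^m,U) := \bigoplus_{F\in\Delta^m\setminus U}\calP_r\Lambda^q(F).
\end{align*}
We call the elements of the latter spaces \emph{distributional forms},
and we write $\omega_F$ for the component of $\omega$ on $F$.

The \emph{horizontal differential} is the contraction with the position vector,
\begin{align*}
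 \kappa : \calP_r\Lambda^q(F)\to\calP_{r+1}\Lambda^{q-1}(F),
 \qquad
 \kappa(f\otimes\eta) := \sum_{v\in F}x_vf\otimes\iota_{p_v}\eta .
\end{align*}
For $G\subseteq F$, the trace $\trace_{F,G}$ sets $x_v=0$ for $v\notin G$ and leaves the factor in $\Lambda^qV^\ast$ unchanged.
The \emph{vertical differential}, or \emph{jump operator}, is
\begin{align*}
 \sfT : \calP_r\Lambda^q(\Delta^m,U)\to\calP_r\Lambda^q(\Delta^{m-1},U),
 \qquad
 (\sfT\omega)_G := \sum_{F\in\Delta^m,\;F\supset G} o(G,F)\trace_{F,G}\omega_F .
\end{align*}
Contractions anticommute, $\partial^2=0$, and $\kappa$ commutes with traces. Hence
\begin{align*}
 \kappa^2=0,\qquad \sfT^2=0,\qquad \kappa\sfT=\sfT\kappa.
\end{align*}
Both operators preserve the \emph{weight} $r+q$.
For each $1\leq j\leq d$ we thus have a double complex
\begin{align}
 \label{eq:double}
 X^j_{m,q} := \calP_{j-q}\Lambda^q(\Delta^m,U),
 \qquad 0\leq m\leq d,\quad 0\leq q\leq j.
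\end{align}
Its total complex $X^j=X^j(\Delta,U)$ is graded by $m+q$ and has the differential $\sfT+(-1)^m\kappa$,
which lowers the degree by one.

A polynomial in the variables $x_v$ acts on distributional forms by multiplication,
where $x_v$ is read as zero on the faces that do not contain $v$.
This action commutes with $\kappa$ and $\sfT$.
We abbreviate $x^F=\prod_{v\in F}x_v$.
The piecewise polynomials \emph{without jumps} form the spaces
\begin{align*}
 \Omega_r(\Delta,U) := \left\{\omega\in\calP_r\Lambda^0(\Delta^d,U) \;\middle|\; \sfT\omega=0\right\}.
\end{align*}

\medskip

We now define the integration map.
For $C\in\Delta^d$, let $[C]$ be the determinant of the vectors $p_v$, $v\in C$, ordered according to the orientation of $C$.
Since $V_C=V$, the coordinates of $C$ are linear forms $x_{C,v}$ on $V$, and the elements of $\calP_r(C)$ are polynomials on $V$.
For $\omega\in\calP_r\Lambda^0(\Delta^d)$ we consider the rational function
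\begin{align}
 \label{eq:integral}
 I(\omega) := \sum_{C\in\Delta^d}\frac{\omega_C}{[C]\prod_{v\in C}x_{C,v}}
\end{align}
on $V$. The following lemma and its proof go back to Brion \cite{Brion}; see also \cite[Section 2]{KaruXiao}.
Note that the subcomplex is void here.

\begin{lemma}
 \label{lem:brion}
 If $\omega\in\Omega_r(\Delta)$, then $I(\omega)$ is a homogeneous polynomial of degree $r-d$.
 In particular, it is zero for $r<d$ and constant for $r=d$.
\end{lemma}

\begin{proof}
 For $G\in\Delta^{d-1}$, let $\ell_G(y)$ be the determinant of $y$ followed by the vectors of $G$, ordered according to its orientation.
 If $C=G\cup\{v\} \in \Delta^d$, then $[C]\,x_{C,v}=o(G,C)\,\ell_G$ by Cramer's rule.
 So $I(\omega)$ has at most simple poles, and these lie along the hyperplanes $V_G$.

 Fix such a hyperplane $H$.
 Each $C\in\Delta^d$ has at most one face $G$ with $V_G=H$, and if it has none, then its summand has no pole along $H$.
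 For each $G$ with $V_G=H$, the summands with $C\supset G$ add up to
 \begin{align*}
  \frac1{\ell_G}\sum_{C\supset G}\frac{o(G,C)\,\omega_C}{\prod_{v\in G}x_{C,v}} .
 \end{align*}
 The sum in this expression has no pole along $H$, and its restriction to $H$ is $(\sfT\omega)_G/x^G=0$.
 So $I(\omega)$ has no pole along $H$.
 A rational function without poles is a polynomial, and the degree is read off from \eqref{eq:integral}.
\end{proof}

\begin{example}
 \label{ex:pairing}
 In our example, the chain $z=1234-1235$ is a cycle of the patch complex $\calC(\Delta;123)$.
 The piecewise polynomial $\omega=x_1x_2x_3\,z$ lies in $\Omega_3(\Delta)$:
 its two traces on $123$ cancel, and it vanishes on all other triangles.
 We find $I(x_4\omega)=1/[1234]$.
 \demo
\end{example}

\section{Homology of the Rows and Columns}
\label{sect:homology}

In this section we compute the homology of \eqref{eq:double} in two ways and compare the results.
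We assume that $d\geq2$ and that $(\Delta,U)$ satisfies the local patch condition.
We fix $1\leq j\leq d$ and write $i=d-j$.
We use the standard fact that a morphism of bounded double complexes is an isomorphism on total homology
if it is an isomorphism on the homology of every row, or of every column \cite[Section 2.7]{Weibel}.

\medskip

We begin with the rows.
Let $V_F^\perp\subseteq V^\ast$ be the annihilator of $V_F$, and define the spaces of \emph{normal forms}
\begin{align*}
 N^j(F) := \Lambda^j(V_F^\perp)\subseteq\calP_0\Lambda^j(F),
 \qquad
 N^j_m := \bigoplus_{F\in\Delta^m\setminus U}N^j(F).
\end{align*}
We have $\dim N^j(F)=\binom{d-|F|}{j}$, so $N^j_m=0$ for $m>i$.
Since $V_F^\perp\subseteq V_G^\perp$ for $G\subseteq F$, these spaces form a complex $N^j$ with the differential $\sfT$.
Its top homology space is
\begin{align*}
 \frakS_i := \{\nu\in N^j_i \mid \sfT\nu=0\}.
\end{align*}

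\begin{lemma}
 \label{lem:rows}
 The inclusion of the normal forms induces isomorphisms $H_m(N^j)\simeq H_{m+j}(X^j)$.
 In particular, $H_d(X^j)\simeq\frakS_i$.
\end{lemma}

\begin{proof}
 The rows are direct sums over the faces $F$.
 We extend the vectors $p_v$, $v\in F$, to a basis of $V$.
 The dual basis gives a decomposition $\Lambda V^\ast\simeq\Lambda V_F^\ast\otimes\Lambda V_F^\perp$.
 Accordingly, the direct sum of all $\calP_r\Lambda^q(F)$, with the differential $\kappa$,
 is the Koszul complex of the variables $x_v$, $v\in F$, tensored with $\Lambda V_F^\perp$.
 The homology of that Koszul complex consists of the constants.
 Hence the homology in weight $j$ is $N^j(F)$, located at $q=j$.
 So the inclusion is an isomorphism on the homology of every row.
\end{proof}

We turn to the columns.
A monomial $x^\alpha$ occurs on a face $F$ precisely if $F$ contains the support $E(\alpha)$ of $\alpha$,
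and its trace on $G \subseteq F$ is $x^\alpha$ or zero, according to whether $G$ contains $E(\alpha)$.
This gives a \emph{geometric decomposition} of the columns into patch complexes,
\begin{align}
 \label{eq:decomposition}
 \big(\calP_r\Lambda^q(\Delta^\bullet,U),\sfT\big)
 \simeq
 \bigoplus_{|\alpha|=r,\;E(\alpha)\in\Delta} x^\alpha\,\calC(\Delta,U;E(\alpha))\otimes\Lambda^qV^\ast .
\end{align}
For $r\geq1$ all the supports are nonempty, so the local patch condition yields the following.

\begin{lemma}
 \label{lem:columns}
 For $r\geq1$, the complex \eqref{eq:decomposition} is exact except at $m=d$,
 where its homology is $\Omega_r(\Delta,U)\otimes\Lambda^qV^\ast$.
 The space $\Omega_r(\Delta,U)$ is spanned by the elements $x^\alpha z$,
 where $|\alpha|=r$ and $z$ is a cycle in $\calC_d(\Delta,U;E(\alpha))$.
 \qed
\end{lemma}

Every $\omega\in\Omega_j(\Delta,U)\subseteq X^j_{d,0}$ is a cycle of total degree $d$.
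By Lemma \ref{lem:rows} it is homologous to a unique element $J\omega\in\frakS_i$.
This defines a linear map
\begin{align*}
 J:\Omega_j(\Delta,U)\to\frakS_i,
\end{align*}
which turns a piecewise polynomial without jumps into a closed form concentrated on the faces with $i$ vertices.

\begin{lemma}
 \label{lem:J}
 If $1\leq i\leq d-1$, then $J$ has rank $h''_i(\Delta,U)$.
 If $i=0$ and $b_1(\Delta,U)=0$, then the kernel of $J$ is $\kappa(\Omega_{d-1}(\Delta,U)\otimes V^\ast)$.
\end{lemma}

\begin{proof}
 The columns with $q<j$ form a subcomplex $Y$ of $X^j$.
 The quotient $X^j/Y$ is $\calC(\Delta,U)\otimes\Lambda^jV^\ast$, with degrees shifted by $j$.
 By Lemma \ref{lem:columns}, $Y$ has the same homology as its subcomplex
 that consists of the spaces $\Omega_{j-q}(\Delta,U)\otimes\Lambda^qV^\ast$ in the degrees $d+q$, where $0 \leq q<j$.
 Hence $H_n(Y)=0$ for $n<d$, and $H_d(Y)$ is a quotient of $\Omega_j(\Delta,U)$.
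 For $j\geq2$ it is the quotient by $\kappa(\Omega_{j-1}(\Delta,U)\otimes V^\ast)$.

 The long exact homology sequence and Lemma \ref{lem:rows} now give
 \begin{align}
  \label{eq:lower}
  H_m(N^j)\simeq\calH_m(\Delta,U)\otimes\Lambda^jV^\ast, \qquad m<i,
 \end{align}
 and an exact sequence
 \begin{align}
  \label{eq:exact}
  \calH_{i+1}(\Delta,U)\otimes\Lambda^jV^\ast
  \longrightarrow H_d(Y)
  \overset{J}{\longrightarrow} \frakS_i
  \longrightarrow \calH_i(\Delta,U)\otimes\Lambda^jV^\ast
  \longrightarrow 0.
 \end{align}
 The second claim is the case $i=0$ of \eqref{eq:exact}.
 By \eqref{eq:h}, the Euler--Poincar\'e formula for $N^j$, and \eqref{eq:lower}, we have
 \begin{align*}
  h_i(\Delta,U)=\sum_{m=0}^i(-1)^{i-m}\dim N^j_m
  =\dim\frakS_i+\binom di\sum_{m=0}^{i-1}(-1)^{i-m}b_m(\Delta,U).
 \end{align*}
 By \eqref{eq:exact}, the rank of $J$ is $\dim\frakS_i-\binom di b_i(\Delta,U)$.
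 Comparison with \eqref{eq:hpp} proves the first claim.
\end{proof}

\begin{remark}
 \label{rem:known}
 For void $U$, the spaces $\Omega_r(\Delta)$ make up the canonical module of the face ring,
 and \eqref{eq:decomposition} corresponds to Gr\"abe's description of that module \cite{Graebe}.
 The complex $N^j$ is a version of the skeletal rigidity complex of Tay, White and Whiteley \cite{TWW}.
 The elements of $\frakS_i$ are known as stresses \cite{Lee} or Minkowski weights \cite{FultonSturmfels},
 and the above value of $\dim\frakS_i$ is Schenzel's formula \cite{Schenzel}.
\end{remark}

The map $J$ is defined by a diagram chase, which is hard to follow through a degeneration.
We therefore detect the components of $J\omega$ with the explicit map $I$.
If $F\in\Delta^i\setminus U$ and $\omega\in\Omega_j(\Delta,U)$,
then $x^F\omega$ lies in $\Omega_d(\Delta)$, because $x^F$ vanishes on every face of $U$.
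So $I(x^F\omega)$ is a scalar.

\begin{lemma}
 \label{lem:residue}
 Let $1\leq i\leq d-1$, $F\in\Delta^i\setminus U$ and $\omega\in\Omega_j(\Delta,U)$.
 Then $(J\omega)_F=0$ if and only if $I(x^F\omega)=0$.
\end{lemma}

\begin{proof}
 We work in the star $S=\{H\in\Delta\mid H\cup F\in\Delta\}$, with void subcomplex.
 If $E\in S$ contains $F$, then $\calC(S;E)=\calC(\Delta,U;E)$.
 Otherwise $\calC(S;E)$ is exact, since coning with a vertex of $F\setminus E$ is a contracting homotopy.
 Hence $S$ satisfies the local patch condition, and $b_1(S)=0$.

 We first show that $\zeta\in\Omega_d(S)$ is a boundary in $X^d(S)$ if and only if $I(\zeta)=0$.
 By Lemma \ref{lem:J}, the boundaries in $\Omega_d(S)$ form the subspace $\kappa(\Omega_{d-1}(S)\otimes V^\ast)$.
 Its codimension is at most one, because $H_d(X^d(S))\simeq N^d(\emptyset)=\Lambda^dV^\ast$.
 The functional $I$ vanishes on this subspace:
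 for $\rho\in\Omega_{d-1}(S)$ and $\theta\in V^\ast$ we have $\kappa(\rho\otimes\theta)=\theta\rho$,
 and $I(\theta\rho)=\theta I(\rho)=0$ by Lemma \ref{lem:brion}.
 On the other hand, a maximal face $C\supseteq F$ has $d$ vertices,
 and the monomial $x^C$ on $C$ is an element of $\Omega_d(S)$ with integral $1/[C]\neq0$.
 So the subspace is the kernel of $I$.

 Next, multiplication by $x^F$ is a chain map $X^j(\Delta,U)\to X^d(S)$.
 Hence $x^F\omega$ is homologous to $x^FJ\omega$.
 The latter has a single component, namely $x^F\otimes(J\omega)_F$ on the face $F$.
 It remains to prove that, for every $H\in S$ and every nonzero $\nu\in N^{d-|H|}(H)$,
 the form $x^H\otimes\nu$ on the face $H$ is not a boundary in $X^d(S)$.

 For $H=\emptyset$ this follows from Lemma \ref{lem:rows}.
 Otherwise let $v\in H$ and $G=H\setminus\{v\}$.
 Contraction with $p_v$ maps the line $N^{d-|G|}(G)$ onto the line $N^{d-|H|}(H)$,
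 so $\nu=\iota_{p_v}\mu$ with a nonzero $\mu\in N^{d-|G|}(G)$.
 Let $\xi$ be the form $x^G\otimes\mu$ on the face $H$.
 Then $\kappa\xi=x^H\otimes\nu$.
 Since $x^G$ vanishes on all proper faces of $H$ other than $G$,
 the jump $\sfT\xi$ is the form $\pm\, x^G\otimes\mu$ on the face $G$.
 So these two forms are homologous up to sign, and induction on $|H|$ finishes the proof.
\end{proof}

Let $M_i(\Delta,U)$ be the span of the monomials $x^F$ with $F\in\Delta^i\setminus U$.
We arrive at the rank formula.

\begin{theorem}
 \label{thm:rank}
 Suppose that $(\Delta,U)$ satisfies the local patch condition, and let $1\leq i\leq d-1$.
 For every realization of $\Delta$, the \emph{residue pairing}
 \begin{align*}
  M_i(\Delta,U)\times\Omega_{d-i}(\Delta,U)\to\kk,
  \qquad
  (f,\omega)\mapsto I(f\omega),
 \end{align*}
 has rank $h''_i(\Delta,U)$.
\end{theorem}

\begin{proof}
 By Lemma \ref{lem:residue}, the kernel of the pairing in the second argument is the kernel of $J$.
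 Now apply Lemma \ref{lem:J}.
\end{proof}

\begin{remark}
 \label{rem:duality}
 Theorem \ref{thm:rank} is an explicit form of a known duality between face rings and their canonical modules.
 For Buchsbaum complexes, that duality is due to Novik and Swartz \cite{NovikSwartz} and to Murai, Novik and Yoshida \cite{MNY}.
 Adiprasito and Yashfe \cite{AdiprasitoYashfe} derive related results from a different double complex.
 What matters below is that the pairing is given by formula \eqref{eq:integral},
 and that neither of the two paired spaces depends on the realization.
\end{remark}

\section{Residue Pairings under Subdivision}
\label{sect:transfer}

In this section we compare the residue pairings of two complexes and prove the main result, Theorem \ref{thm:main}.
At first, $\Delta$ and $\Delta'$ are any complexes whose faces have at most $d$ vertices,
and $\varphi:\Delta'\to\Delta$ is a simplicial map.
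It induces a chain map $\varphi_\ast$, which annihilates the faces on which $\varphi$ is not injective.
It also induces a homomorphism $\varphi^\ast$ of polynomial rings by
\begin{align*}
 \varphi^\ast x_v := \sum_{\varphi(w)=v}x_w .
\end{align*}

We introduce vectors $p_v$ for the vertices $v$ of $\Delta$, vectors $b_w$ for the vertices $w$ of $\Delta'$,
and one more vector $y$.
Each has $d$ entries, and all these entries are independent indeterminates over $\kk$.
Let $\KK$ be the field that they generate.
The vectors $p_v$ realize $\Delta$ over $\KK$, and the vectors
\begin{align}
 \label{eq:family}
 p'_w := p_{\varphi(w)}+s\,b_w
\end{align}
realize $\Delta'$ over $\KK(s)$.
We write $I$ and $I'$ for the two integration maps.
Let $\calO\subset\KK(s)$ be the ring of rational functions without a pole at $s=0$.
By the \emph{order} of a rational function we mean its order of vanishing at $s=0$.

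For a polynomial $f$ with coefficients in $\kk$ and a face $C$ with $d$ vertices, let
\begin{align*}
 t_C(f) := \frac{f|_C\,(y)}{[C]\prod_{v\in C}x_{C,v}(y)}
\end{align*}
be the corresponding summand of \eqref{eq:integral}, evaluated at $y$.
Here $f|_C$ is obtained by substituting $x_{C,v}$ for $x_v$ if $v\in C$, and zero otherwise.
The denominator is nonzero because $y$ is generic.
We use this notation for both complexes.

\begin{lemma}
 \label{lem:limit}
 Let $f$ be a polynomial over $\kk$ in the variables of $\Delta$, and let $D\in(\Delta')^d$.
 Then $t_D(\varphi^\ast f)\in\calO$, and
 \begin{align*}
  t_D(\varphi^\ast f)\big|_{s=0}=
  \begin{cases}
   \varepsilon\, t_C(f) & \text{if } \varphi_\ast D=\varepsilon C \text{ with } C\in\Delta^d,\ \varepsilon=\pm1,\\
   0 & \text{if } \varphi_\ast D=0.
  \end{cases}
 \end{align*}
\end{lemma}

\begin{proof}
 Write $\lambda_w=x_{D,w}(y)$, so that $y=\sum_{w\in D}\lambda_wp'_w$.
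 If $\varphi$ maps $D$ bijectively onto $C$, then the vectors $p'_w$ specialize to the basis of $C$.
 So $[D]$ specializes to $\varepsilon[C]$ and $\lambda_w$ to $x_{C,\varphi(w)}(y)\neq0$, which proves the first case.

 Now let $E=\varphi(D)$ have $d-e$ vertices, where $e\geq1$.
 For each $v\in E$ we choose a vertex $a(v)\in D$ with $\varphi(a(v))=v$.
 Let $W_v$ be the set of the other vertices of $D$ that are mapped to $v$.
 The sets $W_v$ have $e$ elements in total.
 Let $u\geq1$ be the number of those that are nonempty.
 For $w\in W_v$ we have $p'_w-p'_{a(v)}=s(b_w-b_{a(v)})$, and therefore
 \begin{align}
  \label{eq:newbasis}
  y=\sum_{v\in E}\mu_v\,p'_{a(v)}+\sum_{v\in E}\sum_{w\in W_v}\tau_w\,(b_w-b_{a(v)}),
 \end{align}
 where
 \begin{align*}
  \mu_v=\lambda_{a(v)}+\sum_{w\in W_v}\lambda_w,
  \qquad
  \tau_w=s\lambda_w .
 \end{align*}
 At $s=0$, the $d$ vectors on the right-hand side of \eqref{eq:newbasis} become $p_v$ and $b_w-b_{a(v)}$.
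 These form a basis by genericity.
 So the determinant of the $d$ vectors is a unit of $\calO$, and $[D]$ is $\pm s^e$ times this unit.
 Moreover, all $\mu_v$ and $\tau_w$ lie in $\calO$.
 Their values at $s=0$ are the coordinates of $y$ in a basis that does not involve the entries of $y$.
 Hence no nonempty sum of distinct ones among these values is zero.

 It follows that $\lambda_w=\tau_w/s$ has order $-1$ for $w\in W_v$, and that
 \begin{align*}
  \lambda_{a(v)}=\mu_v-\frac1s\sum_{w\in W_v}\tau_w
 \end{align*}
 has order $-1$ if $W_v\neq\emptyset$ and order $0$ otherwise.
 So the denominator $[D]\prod_{w\in D}\lambda_w$ has order $e-e-u=-u$.
 The numerator is obtained from $f$ by substituting $\mu_v$ for $x_v$ if $v\in E$, and zero otherwise.
 Thus it lies in $\calO$.
 We conclude that $t_D(\varphi^\ast f)\in s^u\calO$.
\end{proof}

\begin{example}
 In our example, let $\varphi$ send $w$ to $1$ and fix the other vertices.
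 The tetrahedra $w125$, $w135$ and $w123$ are flattened.
 For each of them the determinant has order $1$, but the two coordinates $\lambda_w$ and $\lambda_1$ have order $-1$.
 The numerator sees only their sum, which has no pole, so the three summands vanish at $s=0$.
 The tetrahedra $1234$ and $w235$ reproduce the two summands of $\Delta$.
 \demo
\end{example}

In order to use this lemma, we have to carry piecewise polynomials without jumps from $\Delta$ to $\Delta'$.
The geometric decomposition reduces this to a condition on chains, which we state over $\kk$.

\begin{definition}
 Let $U\subseteq\Delta$ and $U'\subseteq\Delta'$ be subcomplexes with $\varphi(U')\subseteq U$.
 We say that $\varphi$ \emph{lifts patch cycles} if, for every nonempty $E\in\Delta$ and every cycle $z\in\calC_d(\Delta,U;E)$,
 there is a chain $z'\in\calC_d(\Delta',U')$ such that
 \begin{enumerate}
  \item[(a)] the image of $\varphi_\ast z'$ in $\calC_d(\Delta,U;E)$ is $z$, and
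  \item[(b)] the chain $\partial z'\in\calC_{d-1}(\Delta',U')$ involves no face $G$ with $E\subseteq\varphi(G)$.
 \end{enumerate}
\end{definition}

\begin{lemma}
 \label{lem:transfer}
 Suppose that $(\Delta,U)$ and $(\Delta',U')$ satisfy the local patch condition and that $\varphi$ lifts patch cycles.
 Then $h''_i(\Delta',U')\geq h''_i(\Delta,U)$ for $1\leq i\leq d-1$.
\end{lemma}

\begin{proof}
 By Lemma \ref{lem:columns}, the space $\Omega_{d-i}(\Delta,U)$ over $\KK$ is spanned by elements $\omega=x^\alpha z$,
 where $|\alpha|=d-i\geq1$ and $z$ is a cycle in $\calC_d(\Delta,U;E(\alpha))$ with coefficients in $\kk$.
 For each of these we choose a lift $z'$ and put
 \begin{align*}
  \omega' := \varphi^\ast(x^\alpha)\,z'.
 \end{align*}
 The polynomial $\varphi^\ast(x^\alpha)$ vanishes on every face $G$ with $E(\alpha)\not\subseteq\varphi(G)$.
 So property (b) gives $\sfT\omega'=\varphi^\ast(x^\alpha)\,\partial z'=0$, that is, $\omega'\in\Omega_{d-i}(\Delta',U')$.

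 Let $F\in\Delta^i\setminus U$.
 Then $\varphi^\ast(x^F)$ is the sum of the monomials $x^G$ over all vertex sets $G$ that $\varphi$ maps bijectively onto $F$.
 None of these sets lies in $U'$, and those that are not faces of $\Delta'$ act as zero.
 So $\varphi^\ast(x^F)$ acts as an element of $M_i(\Delta',U')$.
 By Lemma \ref{lem:brion}, the following integrals are constants and may be evaluated at $y$:
 \begin{align*}
  I'\big(\varphi^\ast(x^F)\,\omega'\big)=\sum_D z'_D\;t_D\big(\varphi^\ast(x^Fx^\alpha)\big),
  \qquad
  I(x^F\omega)=\sum_C z_C\;t_C(x^Fx^\alpha).
 \end{align*}
 By Lemma \ref{lem:limit}, the first one lies in $\calO$,
 and its value at $s=0$ is $\sum_C(\varphi_\ast z')_C\,t_C(x^Fx^\alpha)$.
 Only faces $C$ that contain $F\cup E(\alpha)$ contribute to this sum.
 They do not lie in $U$, so $(\varphi_\ast z')_C=z_C$ by property (a). Hence
 \begin{align}
  \label{eq:convergence}
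  I'\big(\varphi^\ast(x^F)\,\omega'\big)\big|_{s=0}=I(x^F\omega).
 \end{align}

 Let $n=h''_i(\Delta,U)$.
 By Theorem \ref{thm:rank} over $\KK$, there are faces $F_1,\dots,F_n$ and spanning elements $\omega_1,\dots,\omega_n$ as above
 such that the matrix with the entries $I(x^{F_k}\omega_l)$ is invertible.
 By \eqref{eq:convergence}, the determinant of the matrix with the entries $I'(\varphi^\ast(x^{F_k})\,\omega'_l)$
 is an element of $\calO$ that does not vanish at $s=0$.
 So the residue pairing of $(\Delta',U')$ over $\KK(s)$ has rank at least $n$.
 That rank is $h''_i(\Delta',U')$, again by Theorem \ref{thm:rank}.
\end{proof}

It remains to find such a map for a subdivision.
Any labeling of the kind used in Sperner's lemma will do.

\begin{lemma}
 \label{lem:sperner}
 Let $\Delta'$ be a homological subdivision of $\Delta$, let $U$ be a subcomplex of $\Delta$, and let $U'=\sigma^{-1}(U)$.
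 For each vertex $w$ of $\Delta'$, choose a vertex $\varphi(w)$ of its carrier.
 Then $\varphi$ is a simplicial map that lifts patch cycles.
\end{lemma}

\begin{proof}
 Since $\sigma$ preserves inclusions, we have $\varphi(G)\subseteq\sigma(G)$ for all $G\in\Delta'$.
 So $\varphi$ is simplicial, and $\varphi(U')\subseteq U$.
 Let $\sd=\sd_\emptyset$ be the chain map of Lemma \ref{lem:sd}.
 We have $\varphi_\ast\sd F=F$ for all $F\in\Delta$.
 Indeed, this holds for $F=\emptyset$.
 For nonempty $F$, the chain $\varphi_\ast\sd F$ involves only subsets of $F$, so it is a multiple of $F$,
 and by induction its boundary is $\partial F\neq0$.

 Let $z\in\calC_d(\Delta,U;E)$ be a cycle, regarded as a chain of $\Delta$ on the faces that contain $E$ and do not lie in $U$.
 Let $z'$ be the class of $\sd z$ in $\calC_d(\Delta',U')$.
 Then (a) holds.
 Every face $G$ that occurs in $\partial\sd z=\sd\partial z$ satisfies $\sigma(G)\subseteq H$ for a face $H$ that occurs in $\partial z$.
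 Since $z$ is a patch cycle, either $H\in U$ or $E\not\subseteq H$.
 In the first case $G\in U'$, and in the second case $E\not\subseteq\varphi(G)$.
 This proves (b).
\end{proof}

We can now prove the main result.

\begin{theorem}
 \label{thm:main}
 Suppose that $(\Delta,U)$ satisfies the local patch condition.
 Let $\Delta'$ be a homological subdivision of $\Delta$, and let $U'=\sigma^{-1}(U)$.
 Then
 \begin{align*}
  h_i(\Delta',U')\geq h_i(\Delta,U),\qquad 0\leq i\leq d.
 \end{align*}
 In particular, $h(\Delta')\geq h(\Delta)$ for every subdivision $\Delta'$
 of a complex $\Delta$ that is Cohen--Macaulay or Buchsbaum over some field.
\end{theorem}

\begin{proof}
 By Corollary \ref{cor:invariance}, the pair $(\Delta',U')$ satisfies the local patch condition
 and has the same Betti numbers as $(\Delta,U)$.
 For $i=0$ we have equality because $U'$ is void exactly when $U$ is, and for $i=d$ we have equality by \eqref{eq:hd}.
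 For $1\leq i\leq d-1$, the corrections in \eqref{eq:hpp} agree for the two pairs, so
 \begin{align*}
  h_i(\Delta',U')-h_i(\Delta,U)=h''_i(\Delta',U')-h''_i(\Delta,U).
 \end{align*}
 This is nonnegative by Lemmas \ref{lem:transfer} and \ref{lem:sperner}.
\end{proof}

The version for pairs gives a sharper bound for a single complex.

\begin{corollary}
 Let $\Gamma\subseteq\Delta$ be Buchsbaum complexes of the same dimension over $\kk$,
 and let $\Delta'$ be a homological subdivision of $\Delta$. Then
 \begin{align*}
  h(\Delta')-h(\Delta)\geq h(\Gamma')-h(\Gamma)\geq0 .
 \end{align*}
 In particular, $h_i(\Delta')\geq h_i(\Delta)+h_i(\Delta'_C)$ for every facet $C$ of $\Delta$ and every $i\geq1$.
\end{corollary}

\begin{proof}
 The pair $(\Delta,\Gamma)$ satisfies the local patch condition, by the long exact sequences of its patch complexes.
 By \eqref{eq:h} we have $h(\Delta,\Gamma)=h(\Delta)-h(\Gamma)$, and likewise for the subdivision.
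 We apply Theorem \ref{thm:main} to $(\Delta,\Gamma)$ and to $\Gamma$.
 For the last claim, we let $\Gamma$ be the simplex $C$, whose $h$-vector is $(1,0,\dots,0)$.
\end{proof}

Next we consider cubical complexes.
A \emph{cubical subdivision} $K'$ of a cubical complex $K$ is defined as in the simplicial case:
the faces whose carrier lies in a nonempty face $F$ form a ball $K'_F$ of dimension $\dim F$,
and its interior faces are those with carrier $F$ \cite[Section 2]{AthCubical}.
If $K$ is pure, then its short cubical $h$-vector satisfies
\begin{align}
 \label{eq:hetyei}
 h^{(sc)}(K)=\sum_v h(\lk_K v),
\end{align}
where $v$ runs over the vertices.
This is an observation of Hetyei \cite[Theorem 9]{Adin}.
Athanasiadis proved monotonicity for locally quasi-geometric subdivisions
and asked whether it holds in general \cite[Corollary 4.6 and Question 4.7]{AthCubical}.

\begin{corollary}
 If the cubical complex $K$ is Buchsbaum over some field,
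 then $h^{(sc)}(K')\geq h^{(sc)}(K)$ for every cubical subdivision $K'$ of $K$.
\end{corollary}

\begin{proof}
 We may assume that $d=\dim K\geq1$.
 The balls $K'_F$ form a regular cell complex with the same face poset as $K$, so $K'$ and $K$ are homeomorphic.
 The Buchsbaum property is topological.
 Hence all vertex links of both complexes are Cohen--Macaulay of dimension $d-1$.
 Their $h$-vectors are nonnegative, for instance by Theorem \ref{thm:rank} and \eqref{eq:hd}.

 Every vertex $v$ of $K$ is also a vertex of $K'$.
 The faces of its link with $m$ vertices correspond to the $m$-cubes that contain $v$,
 so the carrier map induces a map $\lk_{K'}v\to\lk_Kv$.
 Let $G$ be a cube of $K'$ that contains $v$, and let $F$ be a cube of $K$ that contains the carrier of $G$.
 The homology space of Definition \ref{def:homological} is then
 \begin{align*}
  \widetilde H_{m-\dim G-1}(\lk_{K'_F}G)\simeq H_m(|K'_F|,|K'_F|\setminus x),
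 \end{align*}
 where $x$ lies in the relative interior of $G$.
 This is $\kk$ if $G$ is an interior face of the ball $K'_F$ and $m=\dim F$, and zero otherwise.
 So $\lk_{K'}v$ is a homological subdivision of $\lk_Kv$,
 and Theorem \ref{thm:main} gives $h(\lk_{K'}v)\geq h(\lk_Kv)$.
 The new vertices contribute nonnegative terms to \eqref{eq:hetyei}, and the claim follows.
\end{proof}

\begin{remark}
 Lemma \ref{lem:transfer} is not restricted to subdivisions.
 Let $\Delta'$ and $\Delta$ triangulate closed connected manifolds of dimension $d-1$ that are oriented over $\kk$,
 and let $\varphi:\Delta'\to\Delta$ be a simplicial map whose degree $\delta$ is nonzero in $\kk$.
 Every patch cycle of $\Delta$ is a multiple of the restriction of the fundamental cycle,
 and that restriction is lifted by $\delta^{-1}$ times the fundamental cycle of $\Delta'$.
 Hence $h''_i(\Delta')\geq h''_i(\Delta)$ for $1\leq i\leq d-1$.
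\end{remark}

\section{Conclusions}

We have shown that the $h$-vector of a Buchsbaum complex is monotone under all subdivisions.
The separation of the cellwise operator from the jump operator entered twice.
It turned the $h$-numbers into ranks,
and it described the piecewise polynomials without jumps in terms of patch cycles, which can be subdivided.
The two complexes are compared as a whole, so the signs of the local $h$-vectors play no role.

The argument treats one index $i$ at a time.
For a triangulated sphere one may ask whether the differences $g_i=h_i-h_{i-1}$, $i\leq d/2$,
are also monotone under every subdivision.
That would require control of a Lefschetz operator along the family \eqref{eq:family}, which we do not provide.

\end{document}
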